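# Gorensteinification of schemes and of Rees algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every reduced quasi-excellent Noetherian scheme has a Gorenstein blow-up that is an isomorphism over its Gorenstein locus. There is no restriction on dimension or characteristic. Every normal domain with a dualizing complex has a nonzero ideal whose Rees algebra is Gorenstein.

## 1. Introduction

How good a birational model can one construct without resolution of singularities? Resolution is established in characteristic zero (Hironaka, and Temkin [T] for quasi-excellent schemes) and in dimension at most three [CP]. In arbitrary dimension and characteristic, the best established results known to me concern the Cohen–Macaulay (CM) property.

* Following Faltings [F] and Brodmann [B], Kawasaki constructed CM blow-ups [K1] and CM Rees algebras [K2]. Cutkosky and Hà [CH] studied the projective version of the latter problem.
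* Česnavičius [Č] constructed CM modifications of all quasi-excellent Noetherian schemes that preserve the CM locus.
* MacBrough [M] recently constructed models, and Rees algebras, that are both normal and CM.

The next condition between CM and regular is the Gorenstein condition. Gorenstein models have been constructed for special classes, such as blow-ups of regular surfaces [HNO] and Schubert varieties [D]. To my knowledge their existence was open in general, already for fourfolds in characteristic $p$. We prove that they exist.

A blow-up is *$U$-admissible* if its center is disjoint from the open set $U$.

**Theorem A.** *Let $X$ be a reduced quasi-excellent Noetherian scheme and $U\subset X$ a dense Gorenstein open subscheme, for example the whole Gorenstein locus. There is a $U$-admissible blow-up $Y\to X$ such that $Y$ is reduced and Gorenstein and $Y\setminus U$ is the support of an effective Cartier divisor.*

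A resolution does not preserve the Gorenstein locus, so this appears to be new even in characteristic zero. Reducedness cannot be dropped (Example 6.3).

**Theorem B.** *Let $R$ be a normal Noetherian domain of finite dimension. There is a nonzero ideal $I\subset R$ with $R[It]$ Gorenstein if and only if $R$ has a dualizing complex.*

For normal domains, this strengthens Kawasaki's arithmetic Macaulayfication from CM to Gorenstein.

The models in Theorems A and B are not claimed to be normal. We obtain normality under a hypothesis in codimension two.

**Theorem C.** *Let $X$ be a normal projective variety over an algebraically closed field that is Gorenstein in codimension two. There is a projective birational morphism $Y\to X$ with $Y$ normal and Gorenstein.*

The proof also gives Theorem A with "normal and CM" in place of "Gorenstein". I have seen only part of [M], and claim no priority for that by-product or for any overlap in technique. No earlier Macaulayfication theorem is used below.

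**Method.** Our approach resembles that of [CH], whose multigraded viewpoint we use in §4.2. In [CH], forms chosen from annihilators of local cohomology, following Kawasaki, are blown up. A blow-up is also treated as the graph of the map given by forms of large degree, and its multigraded coordinate ring is studied one group of variables at a time, as in Hyry [H].

We blow up *pencils* of such forms and take the $(S_2)$-hull after each one. The failure of the CM property then stays constant along the parameter spaces of the pencils (Proposition 3.1). An $(S_2)$ sheaf is CM in codimension two, so the failure must disappear after finitely many steps. One further pencil, an anticanonical one, makes the canonical sheaf invertible.

The Noetherian induction in §6, and the use of a power of the boundary as one equation in §5, come from [Č].

## 2. Duality

All schemes are Noetherian. The *codimension* of a point $z$ is $\dim\mathcal O_z$.

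Let $P$ be an $(S_2)$ scheme with a dualizing complex $K_P$. Then $P$ is finite-dimensional, universally catenary and locally equidimensional [EGA, 5.10.9]. We always shift $K_P$ to lie in degree $0$ at the generic points. It is then unique up to an invertible sheaf.

A coherent sheaf $\mathcal M$ has *pure codimension $j$* if all generic points of its support have codimension $j$. In that case $\dim\mathcal M_z=\dim\mathcal O_{P,z}-j$ on the support. Put
$$D\mathcal M=R\mathcal Hom(\mathcal M,K_P[j]),\qquad \mathcal M^\dagger=H^0(D\mathcal M),\qquad \Delta(\mathcal M)=\tau_{\ge1}D\mathcal M .$$
We use the following standard facts; see [S] for the first two.

**(D1)** By local duality, $D\mathcal M$ lies in degrees $\ge0$, and the support of $\Delta(\mathcal M)$ is the non-CM locus of $\mathcal M$.

**(D2)** The sheaf $\mathcal M^\dagger$ is $(S_2)$ and has the same support as $\mathcal M$. The map $\mathcal M\to\mathcal M^{\dagger\dagger}$ is an isomorphism wherever $\mathcal M$ is $(S_2)$. A map between $(S_2)$ sheaves of pure codimension $j$ is an isomorphism if it is so at all points of codimension $\le j+1$.

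Call $\mathcal M\to\widetilde{\mathcal M}$ a *hull* if $\widetilde{\mathcal M}$ is $(S_2)$ of pure codimension $j$ and the map is an isomorphism at all points of codimension $\le j+1$. Then $\widetilde{\mathcal M}^\dagger\cong\mathcal M^\dagger$, and hence $\widetilde{\mathcal M}\cong\mathcal M^{\dagger\dagger}$. A finite birational morphism is called a hull if its map of structure sheaves is one.

**(D3)** Let $\nu:Y\to P$ be finite and send all generic points to points of codimension $j$. The dimension formula gives $\operatorname{codim}y=\operatorname{codim}\nu(y)-j$. Hence $Y$ is $(S_2)$, or CM, exactly when $\nu_*\mathcal O_Y$ is. Put
$$K_Y=\nu^!K_P[j],\qquad \omega_Y=H^0(K_Y),\qquad \Delta_Y=\tau_{\ge1}K_Y.$$
Finite duality gives $\nu_*\omega_Y=(\nu_*\mathcal O_Y)^\dagger$ and $\nu_*\Delta_Y=\Delta(\nu_*\mathcal O_Y)$.

**(D4)** For a bounded complex $C$ with coherent cohomology, put $\mathfrak a(C)=\prod_i\operatorname{Ann}H^i(C)$. On an affine scheme, every element of $\mathfrak a(C)$ acts as zero on $C$ in the derived category. This follows by induction from the truncation triangles.

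The next lemma is a form of the classical fact that the quotient by a canonical ideal is Gorenstein [BH, 3.3.18].

**Lemma 2.1.** *Let $W$ be $(S_2)$ with a dualizing complex. Let $T\subset W$ be a closed subscheme with ideal $\mathcal I\cong\omega_W\otimes\mathcal N^{-1}$, where $\mathcal N$ is invertible. Then:*

1. *all associated points of $T$ have codimension one in $W$;*
2. *$T$ is Gorenstein wherever $W$ is CM;*
3. *if $\rho:\widetilde T\to T$ is a hull, then $\omega_{\widetilde T}\cong\rho^*(\mathcal N|_T)$.*

*Proof.* By (D2), $\mathcal End(\omega_W)=\mathcal O_W$. So $\mathcal I$ is faithful, and is therefore the unit ideal at generic points. Both $\mathcal I$ and $\mathcal O_W$ are $(S_2)$, so the depth lemma gives (1).

Dualizing $0\to\mathcal I\to\mathcal O_W\to\mathcal O_T\to0$ gives
$$0\to\omega_W\to\mathcal Hom(\mathcal I,\omega_W)=\mathcal N\to\omega_T\to H^1(K_W).$$
The image of $\omega_W$ is $\mathcal I\mathcal N$. We obtain a map $\mathcal N|_T\to\omega_T$ that is an isomorphism wherever $W$ is CM. At such points $\mathcal I$ is maximal CM, so $T$ is CM. This proves (2).

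These points include all points of codimension $\le1$ of $T$. Since $\omega_T=\rho_*\omega_{\widetilde T}$, we get a map $\rho^*(\mathcal N|_T)\to\omega_{\widetilde T}$ of $(S_2)$ sheaves that is an isomorphism in codimension $\le1$. This proves (3). ∎

For graded rings, all maps in this proof are homogeneous.

## 3. Uniform sheaves

Fix an $(S_2)$ scheme $S$ with a dualizing complex. A *fibration* is a smooth surjective morphism of finite type with geometrically connected fibers. For a fibration $p:P\to S$, the scheme $P$ is $(S_2)$, and $K_P$ is a twist of $p^*K_S$ by an invertible sheaf.

Call a complex on $P$ *constant* if, locally on $P$, it is isomorphic in the derived category to the pullback of a bounded complex with coherent cohomology on an open subset of $S$. Since $p$ is flat, constant complexes are stable under shifts, finite sums, truncations, invertible twists and $R\mathcal Hom(-,K_P)$.

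Call a sheaf $\mathcal M$ of pure codimension on $P$ *uniform* if $\Delta(\mathcal M)$ is constant. If $P=S$, every such sheaf is uniform. Pullback along a further fibration $P'\to P$ preserves uniformity.

**Proposition 3.1.** *Let $p:P\to S$ be a fibration and $\mathcal M$ a uniform sheaf of pure codimension $j$.*

**(a)** *Let $0\to\mathcal N\xrightarrow{h}\mathcal M\to\mathcal Q\to0$ be exact, with $\mathcal N$ uniform of pure codimension $j$ and $\mathcal Q$ of pure codimension $j+1$. If $\Delta(h):\Delta(\mathcal M)\to\Delta(\mathcal N)$ is locally zero, then $\mathcal Q$ is uniform.*

**(b)** *The sheaf $\mathcal M^\dagger$ is uniform. Hence so is a hull of $\mathcal M$.*

**(c)** *If $\mathcal M$ is $(S_2)$, its non-CM locus is $p^{-1}(Z)$ for a closed set $Z\subset S$ whose points have codimension $\ge j+3$. In particular, $\mathcal M$ is then CM if $j\ge\dim S-2$.*

*Proof.* (a) Represent $D\mathcal M\to D\mathcal N$ by a map of complexes $\alpha$. Its cone is $D\mathcal Q$. The cone of $\tau_{\le0}\alpha$ is a subcomplex in degrees $\le0$, and the quotient is a cone of $\Delta(h)$. Thus, locally,
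$$\Delta(\mathcal Q)\cong\tau_{\ge1}\operatorname{Cone}\Delta(h)\cong\tau_{\ge1}\big(\Delta(\mathcal N)\oplus\Delta(\mathcal M)[1]\big),$$
which is constant.

(b) Put $C=R\mathcal Hom(\Delta(\mathcal M),K_P[j])$, a constant complex. Dualizing the triangle $\mathcal M^\dagger\to D\mathcal M\to\Delta(\mathcal M)$ gives a triangle
$$\mathcal M\to D(\mathcal M^\dagger)\to C[1].$$
As $\mathcal M$ lies in degree $0$, we have $\Delta(\mathcal M^\dagger)\cong\tau_{\ge1}(C[1])$, which is constant. For the hull, apply this twice and use (D2).

(c) The support of a constant complex meets each fiber in an open and closed subset. Hence $\operatorname{Supp}\Delta(\mathcal M)=p^{-1}(Z)$ for some $Z$, which is closed because $p$ is open and surjective.

Let $s\in Z$ and let $\eta$ be the generic point of $p^{-1}(s)$. The module $\mathcal M_\eta$ is $(S_2)$ and not CM. Therefore
$$3\le\dim\mathcal M_\eta=\dim\mathcal O_{P,\eta}-j=\dim\mathcal O_{S,s}-j. \qquad ∎$$

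## 4. Proof of Theorem B

If $R[It]$ is Gorenstein, then $R$ is a quotient of a Gorenstein ring of finite dimension, so it has a dualizing complex.

Conversely, suppose $R$ has a dualizing complex $K_R$, and let $Q$ be its fraction field. Put
$$B_j=R[u_1,v_1,\dots,u_j,v_j],\qquad \deg u_i=\deg v_i=e_i\in\mathbb Z^j.$$
Write $\mathbf 1=(1,\dots,1)$. We compute graded canonical modules using $K_{B_j}=K_R\otimes_RB_j(-2\cdot\mathbf 1)$. Uniformity refers to the fibration $\operatorname{Spec}B_j\to\operatorname{Spec}R$.

### 4.1. A multigraded Gorenstein ring

Starting with $G_0=R$, we construct graded $R$-subalgebras $G_j\subset Q[t_1,\dots,t_j]$ with these properties for $j\ge1$:

* $G_j$ is finite over $B_j$ through $u_i\mapsto f_it_i$ and $v_i\mapsto g_it_i$, for some $f_i,g_i\in Q^\times$. In particular, it has pure codimension $j$ over $B_j$.
* $G_j$ is $(S_2)$ and uniform.
* $\omega_{G_j}\cong G_j(-\mathbf 1)$.

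Given $G_j$, put $W=G_j[u,v]$. We choose $f,g$ as follows, and put $h=gu-fv$ and $T=G_j[ft,gt]$.

*The case $j=0$.* Regard $\omega_R$ as a divisorial fractional ideal, and put $\mathfrak a=\mathfrak a(\Delta(R))$. No prime of height $\le2$ contains $\mathfrak a$. Choose $0\neq f\in\mathfrak a\,\omega_R^{-1}$. It generates $\omega_R^{-1}$ at all but finitely many height-one primes. Choose $0\ne g\in\mathfrak a\,\omega_R^{-1}$ generating $\omega_R^{-1}$ at the remaining ones.

The divisorial ideal $h\,\omega_RW$ is not contained in $\mathfrak pW$ for any height-one prime $\mathfrak p$ of $R$. It therefore equals $W\cap hQ[u,v]$, the kernel of $W\to T$. This gives an exact sequence
$$0\to\omega_R[u,v](-1)\xrightarrow{h}W\to T\to0.$$
By (D4) and the linearity of $\Delta$, we have $\Delta(h)=0$.

*The case $j\ge1$.* If $G_j$ is CM, stop. Otherwise put $\mathfrak c=R\cap\mathfrak a(\Delta(G_j))$. Then $V(\mathfrak c)$ is the set $Z$ of Proposition 3.1(c). By (D3), every prime of $G_j$ containing $\mathfrak c$ has height at least three.

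Choose $0\ne f\in\mathfrak c$. The associated primes of $G_j/fG_j$ have height one, so prime avoidance gives $g\in\mathfrak c$ such that $f,g$ is a regular sequence on $G_j$. Hence $T=W/hW$. Again $\Delta(h)=0$ by (D4).

*The hull.* In both cases $T$ is uniform by Proposition 3.1(a). Its ideal in $W$ is isomorphic to $\omega_W(\mathbf 1)$, where now $\mathbf 1\in\mathbb Z^{j+1}$. Put
$$G_{j+1}=T^{\dagger\dagger}=\operatorname{End}_T(\omega_T).$$
The module $\omega_T$ is graded and torsion-free of rank one. So $G_{j+1}$ is a graded finite birational extension of $T$, and it lies in $Q[t_1,\dots,t_{j+1}]$. It is a hull of $T$ by (D2). It is uniform by Proposition 3.1(b), and $\omega_{G_{j+1}}\cong G_{j+1}(-\mathbf 1)$ by Lemma 2.1(3).

By Proposition 3.1(c), the process stops at a CM ring $G=G_r$ with $r\ge1$. Its degree-zero part is finite over $R$ and lies in $Q$, so it equals $R$.

### 4.2. The diagonal

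We use graded local duality in the following form. Let $C$ be a ring with a dualizing complex, let $B=C[x_1,\dots,x_m]$ have its standard grading, and let $M$ be a finite graded $B$-module. Then each $R\Gamma_{(x)}(M)_n$ has finitely generated cohomology over $C$, and naturally in $M$,
$$R\mathrm{Hom}_C\big(R\Gamma_{(x)}(M)_{-n},K_C\big)\cong R\mathrm{Hom}_B\big(M,K_C\otimes_C B(-m)\big)_n[m]. \tag{1}$$
This is checked on a graded free resolution of $M$.

Fix $i$ and put $\mathfrak b_i=(u_i,v_i)$. Apply (1) to the $i$-th grading of $G$, with $C$ the polynomial ring over $R$ in the other variables. Since $G$ is CM and $\omega_G\cong G(-\mathbf 1)$ vanishes in $i$-th degrees $\le0$, we get
$$R\Gamma_{\mathfrak b_i}(G)_{\mathbf n}=0\quad\text{whenever }n_i\ge0. \tag{2}$$

The Koszul complex of $u_i,v_i$ on $G$ is quasi-isomorphic to the one on $R\Gamma_{\mathfrak b_i}(G)$. By (2) it is exact in degrees with $n_i\ge2$, so $(G/\mathfrak b_iG)_{\mathbf n}=0$ in those degrees. Applying this for each $i$ shows that
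$$A=\bigoplus_{n\ge0}G_{n\mathbf 1}$$
is generated over $R$ by $A_1$. Now $A_1$ is isomorphic to a nonzero ideal $I$ of $R$, and so $A\cong R[It]$.

The ring $G$ defines a scheme $Y=\operatorname{Proj}A$, finite over $(\mathbb P^1_R)^r$. Let $\pi:Y\to\operatorname{Spec}R$ be the projection and write $\mathcal O_Y(n)=\mathcal O_Y(n\mathbf 1)$. Sheafifying $K_G\cong G(-\mathbf 1)$ gives $\pi^!K_R\cong\mathcal O_Y(-1)$.

Let $\check C_i$ be the complex $B_r[u_i^{-1}]\oplus B_r[v_i^{-1}]\to B_r[(u_iv_i)^{-1}]$. The degree-$\mathbf n$ part of $G\otimes\check C_1\otimes\cdots\otimes\check C_r$ computes $R\Gamma(Y,\mathcal O_Y(\mathbf n))$. By (2), $G\to G\otimes\check C_i$ is a quasi-isomorphism in degrees with $n_i\ge0$. It remains so after inverting variables with other indices. Hence
$$R\Gamma(Y,\mathcal O_Y(n))=A_n\quad\text{for }n\ge0. \tag{3}$$

It follows that $R\Gamma_{A_+}(A)_{-n}$ is zero for $n\le0$ and equals $R\Gamma(Y,\mathcal O_Y(-n))[-1]$ for $n\ge1$. Apply (1) to $A$, with $C=R$. The graded dualizing complex of $A$ vanishes in degrees $n\le0$. In degree $n\ge1$ it is, up to a shift independent of $n$,
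$$R\mathrm{Hom}_R\big(R\Gamma(Y,\mathcal O_Y(-n)),K_R\big)\cong R\Gamma(Y,\mathcal O_Y(n-1))=A_{n-1}.$$
Here we used duality for $\pi$ and then (3). By naturality, these identifications commute with multiplication by homogeneous elements of $A$. So the dualizing complex of $A$ is a shift of $A(-1)$, and $A$ is Gorenstein. ∎

## 5. Modifications over a complete local ring

We first prove a weak Bertini lemma over any field. The use of $p$-th powers to keep a derivative fixed is borrowed from Poonen [P].

**Lemma 5.1.** *Let $F$ be a reduced projective scheme over a field $k$, and let $\mathcal L$ be ample. Let $\mathcal I\subset\mathcal O_F$ be a coherent ideal that is the unit ideal at all points of codimension $\le1$. Let $\Sigma$ be a finite set of points of codimension one. For infinitely many $n>0$ there is $g\in H^0(F,\mathcal I\mathcal L^n)$ such that:*

* *$g$ vanishes at no generic point of $F$ and at no point of $\Sigma$;*
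* *$g\notin\mathfrak m_\xi^2\mathcal L^n_\xi$ at every point $\xi$ of codimension one.*

*Proof.* In characteristic zero, add to $\Sigma$ the singular points of codimension one. For large $n$ the sheaf $\mathcal I\mathcal L^n$ is globally generated. A general section works, by Bertini's theorem on $F_{\rm reg}\setminus V(\mathcal I)$.

Suppose the characteristic is $p>0$. Zero-dimensional components can be treated separately, so assume there are none. Then $\Omega_{F/k}$ is generically free of positive rank. So there are a dense open set $V$, disjoint from $\Sigma$, and a function $t\in\mathcal O(V)$ such that $dt\neq 0$ in $\Omega_{F/k}\otimes k(z)$ for all $z\in V$.

By homogeneous prime avoidance, we may shrink $V$ to the nonvanishing locus of some $a\in H^0(\mathcal I\mathcal L^m)$ with $m>0$. Likewise, choose $b\in H^0(\mathcal I\mathcal L^{m'})$ that vanishes at none of the finitely many codimension-one points outside $V$. After taking powers, $m=m'$.

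For large $l$, the section $a^{pl-1}t$ extends to a global section $s$. Put $g=as+b^{pl}$. At codimension-one points outside $V$, the section $g$ does not vanish. On $V$, the function $g/a^{pl}=t+(b/a)^{pl}$ has differential $dt$, so it lies in no $\mathfrak m_z^2$. In particular it is nonzero at the generic points. ∎

Let $\Lambda$ be a complete Noetherian local ring, possibly a field. A *pair* $(Y,E)$ consists of a reduced projective $\Lambda$-scheme $Y$ and an effective Cartier divisor $E$ supported in the closed fiber. Write $U=Y\setminus E$.

A $U$-admissible blow-up of $Y$, with the pullback of $E$, is again a pair. A composite of $U$-admissible blow-ups is a $U$-admissible blow-up [RG, 5.1.4].

Call the pair *good* if $U$ is CM, $Y$ is $(S_2)$, and $Y$ is regular at the generic points of $E$.

**Lemma 5.2.** *Let $(Y,E)$ be a pair with $U$ CM. The integral closure $\rho:\widetilde Y\to Y$ of $Y$ in $U$ is a finite $U$-admissible blow-up, and the resulting pair is good. If $Y$ is regular at the generic points of $E$, then $\rho$ is a hull.*

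*Proof.* The map is finite because $Y$ is reduced and excellent. For large $n$, the sheaf $\mathcal J=(\rho_*\mathcal O_{\widetilde Y})(-nE)$ is an ideal of $\mathcal O_Y$. Its powers are $\mathcal J^m=(\rho_*\mathcal O_{\widetilde Y})(-mnE)$ for $m\geq 1$, so its blow-up is $\widetilde Y$.

Let $(O,\mathfrak n)$ be a local ring of $\widetilde Y$ of depth one, at a point over $E$, and let $e$ be a local equation of $E$. There is $x\in e^{-1}O\setminus O$ with $x\mathfrak n\subset O$. If $x\mathfrak n\subset\mathfrak n$, then $x$ would be integral over $O$, which is impossible. Thus $\mathfrak n$ is invertible and $O$ is a discrete valuation ring. All other points over $E$ have depth at least two, so the pair is good.

Under the last hypothesis, $\rho$ is an isomorphism over all points of codimension $\le1$. ∎

**Proposition 5.3.** *A good pair $(Y,E)$ has a $U$-admissible blow-up $Y'$ that is good and CM. If $\omega_Y$ is invertible, one can take $Y'$ Gorenstein.*

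*Proof.* Put $S=P_0=Y_0=Y$. We construct towers of $\mathbb P^1$-bundles $P_j\to\dots\to P_0$, good $U$-admissible blow-ups $(Y_j,E_j)$ of $Y$, and finite $S$-morphisms $\nu_j:Y_j\to P_j$, such that $\nu_{j*}\mathcal O_{Y_j}$ is uniform. Over $U$ the map $\nu_j$ is a section of $P_j\to S$, so this sheaf has pure codimension $j$. By Proposition 3.1(c), some $Y_j$ is CM, and we stop there.

*Choice of the pencil.* Suppose $Y_j$ is not CM, and put $\mathfrak a=\mathfrak a(\Delta_{Y_j})$. Its zero set lies in $E_j$ and has codimension $\ge3$ in $Y_j$. Choose $N\ge1$ with $\mathcal O(-NE_j)\subset\mathfrak a$, and let $f$ be the canonical section of $\mathcal O(NE_j)$.

Let $\mathcal L$ be ample on $P_j$. The scheme $F=(E_j)_{\rm red}$ is projective over the residue field of $\Lambda$. Let $\Sigma$ be the set of codimension-one points of $F$ at which $Y_j$ is singular. It is finite, because the singular locus of $Y_j$ is closed and contains no generic point of $F$.

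Apply Lemma 5.1 to $\mathfrak a\mathcal O_F$, $\Sigma$ and $\nu_j^*\mathcal L|_F$, with $n$ large. By Serre vanishing, the resulting section lifts to $g\in H^0(Y_j,\mathfrak a\otimes\nu_j^*\mathcal L^n)$. Since $Y_j$ is $(S_2)$, the sequence $f,g$ is regular along $V(f,g)$. Moreover:

$(*)$ At every point $y\in V(f,g)$ of codimension two in $Y_j$, the ring $\mathcal O_{Y_j,y}$ is regular and $g\notin\mathfrak m_y^2$.

*Its graph.* Let $P_{j+1}\to P_j$ be the bundle of lines in $\mathcal O_{P_j}(NE)\oplus\mathcal L^n$, with homogeneous coordinates $u,v$. Put
$$W=Y_j\times_{P_j}P_{j+1},\qquad h=gu-fv,\qquad T=V(h)\subset W.$$
Then $T$ is the blow-up of $V(f,g)$, which is $U$-admissible.

Locally $h$ lies in $\mathfrak a\mathcal O_W=\mathfrak a(\Delta_W)$. By (D4), it acts as zero on $\Delta_W$ over every small affine open subset of $P_{j+1}$. By (D3) and Proposition 3.1(a), the direct image of $\mathcal O_T$ on $P_{j+1}$ is uniform.

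*Regularity along the boundary.* Let $z$ be a generic point of the pullback of $E$ to $T$, and let $y\in E_j$ be its image. If $g(y)\ne0$, then $T\to Y_j$ is an isomorphism near $y$, so $T$ is regular at $z$.

Otherwise $y$ has codimension $\ge2$ in $Y_j$, while $z$ has codimension two in $W$. So $y$ has codimension two, and $z$ is the generic point of the fiber of $W$ over $y$. With $w=v/u$, we have
$$\mathcal O_{W,z}=\mathcal O_{Y_j,y}[w]_{\mathfrak m_y[w]}.$$
By $(*)$, this ring is regular and $g-fw\notin\mathfrak m_z^2$. Again $T$ is regular at $z$.

*The hull.* Put $Y_{j+1}=\widetilde T$. By Lemma 5.2 it is good and is a hull of $T$. Its direct image on $P_{j+1}$ is uniform by Proposition 3.1(b). This completes the induction.

If $\omega_{Y_j}$ is invertible, then $\omega_W$ and the ideal of $T$ are both invertible. Lemma 2.1(3) shows that $\omega_{Y_{j+1}}$ is invertible. This proves the last assertion. ∎

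**Proposition 5.4.** *A pair $(Y,E)$ with $U$ Gorenstein has a Gorenstein $U$-admissible blow-up.*

*Proof.* By Lemma 5.2, we may assume that the pair is good. Fix $K_Y$, and on each further blow-up $\pi$ use $\pi^!K_Y$. Thus the invertible sheaf $\omega_U$ stays fixed.

By flattening [RG, 5.2.2], the strict transform of $\omega_Y$ on some $U$-admissible blow-up is invertible. Now apply Lemma 5.2 and Proposition 5.3. We may then assume that $Y$ is good and CM, and that $\omega_U\cong\mathcal N|_U$ for an invertible sheaf $\mathcal N$ on $Y$.

After replacing $\mathcal N$ by $\mathcal N(nE)$ for large $n$, this isomorphism identifies $\omega_Y\otimes\mathcal N^{-1}$ with an ideal $\mathcal I\subset\mathcal O_Y$ such that $\mathcal I|_U=\mathcal O_U$.

The ideal $\mathcal I$ is invertible at the generic points of $E$. Choose distinct closed points, one on each component of $E$, at which it is invertible. By Serre vanishing, for a sufficiently ample $\mathcal L$ there is a map $\phi:\mathcal I\to\mathcal L$ that is an isomorphism at these points. It is then an isomorphism at the generic points of $E$. Over $U$ we regard $\phi$ as a section of $\mathcal L$.

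Let $q:W\to Y$ be the bundle of lines in $\mathcal O_Y\oplus\mathcal L$, with coordinates $u,v$. Consider
$$\phi u-v:\ q^*(\mathcal I\otimes\mathcal L^{-1})(-1)\longrightarrow\mathcal O_W.$$
Over $U$, this map is injective and cuts out the graph of $\phi$. Its source has no nonzero sections supported over $E$, so it is injective everywhere.

Let $T$ be the subscheme defined by the image. The scheme $W$ is CM, and the ideal of $T$ is an invertible twist of $\omega_W$. By Lemma 2.1, $T$ is Gorenstein and its associated points have codimension one in $W$.

A codimension-one point of $W$ lying over $E$ is the generic point of the fiber over a generic point $\eta$ of $E$. If $e$ generates $\mathcal I_\eta$, the equation of $T$ there is $\phi(e)u-ev$, and $\phi(e)$ is a unit. So $T$ does not contain that point.

Thus $T$ has no associated point over $E$, and it is the schematic closure of the graph of $\phi|_U$. This closure is the blow-up of the ideal $(\mathcal O_Y+\phi\mathcal L^{-1})(-mE)$ for large $m$, which is $U$-admissible. ∎

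## 6. Global results

Let $\mathbf P$ be either "Gorenstein" or "normal and CM". The first case of the following theorem is Theorem A.

**Theorem 6.1.** *Let $X$ be reduced, quasi-excellent and Noetherian, and let $U$ be a dense open subscheme with property $\mathbf P$. There is a $U$-admissible blow-up $Y\to X$ such that $Y$ is reduced, has $\mathbf P$, and $Y\setminus U$ is the support of an effective Cartier divisor.*

*Proof.* The $\mathbf P$-locus of a quasi-excellent scheme is open. Reducedness and $\mathbf P$ ascend along regular morphisms and descend along faithfully flat ones [Mat, §§23, 24, 32].

Blow-ups of reduced schemes are reduced. Blowing up $X\setminus U$ first takes care of the last assertion.

Among all $U$-admissible blow-ups $Y\to X$, choose one for which the image $Z\subset X$ of the non-$\mathbf P$ locus is minimal. This is possible because these images are closed. Suppose $Z\ne\emptyset$. Let $x$ be a generic point of $Z$, and put $\Lambda=\widehat{\mathcal O}_{X,x}$.

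The morphism $Y_\Lambda\to Y$ is regular. So $Y_\Lambda$ is reduced, and the complement $V$ of its closed fiber has $\mathbf P$. Blowing up the closed fiber gives a pair with open part $V$.

This pair has a $V$-admissible blow-up with property $\mathbf P$. In the Gorenstein case, use Proposition 5.4. In the other case, use Lemma 5.2 and Proposition 5.3; a good pair with normal open part is normal by Serre's criterion.

We have found an ideal $\mathcal J$ on $Y_\Lambda$, containing a power of $\mathfrak m_x$, whose blow-up has $\mathbf P$. Since $\Lambda/\mathfrak m_x^n\Lambda=\mathcal O_{X,x}/\mathfrak m_x^n$, the subscheme $V(\mathcal J)$ descends to $Y\times_X\operatorname{Spec}\mathcal O_{X,x}$. Let $Y'\to Y$ be the blow-up of its schematic closure in $Y$. The center lies over $\overline{\{x\}}\subset Z$, so $Y'\to X$ is a $U$-admissible blow-up.

Blowing up commutes with flat base change, so $Y'$ has $\mathbf P$ at all points over $x$. It agrees with $Y$ over $X\setminus Z$. The image of its non-$\mathbf P$ locus therefore lies in $Z\setminus\{x\}$, contradicting minimality. ∎

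**Corollary 6.2.**

1. *Every reduced separated Gorenstein scheme of finite type over a quasi-excellent Noetherian base has a Gorenstein compactification whose boundary is the support of an effective Cartier divisor.*
2. *Every smooth projective variety over a number field has a flat projective Gorenstein model over the ring of integers.*

*Proof.* For (1), apply Theorem A to a reduced Nagata compactification. For (2), apply it to the closure in a projective space over the ring of integers, with $U$ the Gorenstein locus. The result is reduced and all its components dominate the base, so it is flat. ∎

The corresponding statements for CM schemes are in [Č].

**Proof of Theorem C.** Let $X^\circ$ be the locus where $\omega_X$ is invertible. Its complement has codimension $\ge3$. For $\mathcal L$ sufficiently ample, the global sections of $\mathcal Hom(\omega_X,\mathcal L)$ define an immersion of $X^\circ$.

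Choose two general sections $f,g$, and let $C\subset X^\circ$ be their common zero scheme. By Bertini's theorem, $C$ is empty or has codimension two, and $C\cap X_{\rm reg}$ is smooth. Moreover, the set $Z=(X\setminus X^\circ)\cup(C\cap X_{\rm sing})$ has codimension $\ge3$.

The injection
$$gu-fv:(\omega_X\otimes\mathcal L^{-1})\boxtimes\mathcal O(-1)\to\mathcal O_{X\times\mathbb P^1}$$
defines a subscheme $T$ to which Lemma 2.1 applies. Over $X\setminus Z$ it is the blow-up of a smooth center contained in the smooth locus, so it is normal there. The preimage of $Z$ has codimension $\ge2$ in $T$.

Thus $T$ is integral and regular in codimension one. Its normalization $\widetilde T$ is a hull, so $\omega_{\widetilde T}$ is invertible by Lemma 2.1(3).

Take $\Lambda$ to be the ground field, and let $E$ be an effective Cartier divisor containing the non-CM locus of $\widetilde T$. Then $(\widetilde T,E)$ is good. Proposition 5.3 gives a good Gorenstein blow-up, which is normal by Serre's criterion. ∎

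**Example 6.3.** Macaulayfication does not require reducedness [Č]. Theorem A does, even for generically Gorenstein schemes. Let $V=k[[t]]$ and
$$X=\operatorname{Spec}V[x,y]/(xy,\ x^2-ty^2,\ y^3).$$
Its generic fiber is the spectrum of the complete intersection $Q=k((t))[x,y]/(xy,x^2-ty^2)$.

Suppose $Y\to X$ is proper and birational with $Y$ Gorenstein. Then $Y$ has no embedded points, so it is flat over $V$, and hence finite. Write $Y=\operatorname{Spec}B$ with $B\subset Q$. The $B$-module $\operatorname{Hom}_V(B,V)$ is free on one generator $\lambda$.

The form $(a,b)\mapsto\lambda(ab)$ is unimodular on $B$, so its determinant in any basis of $Q$ is nonzero and has even valuation. In the basis $1,x,y,y^2$, the determinant is $-t\,\lambda(y^2)^4$. This is a contradiction.
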